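\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Bot}{\mathrm{Bot}}
\newcommand{\Far}{\mathrm{Far}}
\newcommand{\maxcut}{\textsc{Max Cut}}
\newcommand{\minbis}{\textsc{Min Bisection}}

\title{Computing Euclidean maximum cuts in polynomial time\\ in every fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A cut of a finite point set is a partition into two parts, and its value is the sum of the distances between points in different parts. Finding a cut of maximum value is equivalent to min-sum 2-clustering. For Euclidean distances the problem is polynomial-time solvable on the line and NP-hard when the dimension is part of the input. Its complexity in fixed dimension, and in particular in the plane, has remained open.

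We give a deterministic polynomial-time algorithm for every fixed dimension. More generally, we show that an $n$-point metric of doubling dimension $D$ has at most $n^{2^{\Oh(D^2)}}$ maximum cuts, and that all of them can be listed within the same time bound. For Euclidean distances, exact real arithmetic is needed only to select the best cut from a list of polynomial size.

In contrast, we prove that finding a bisection of minimum value is NP-hard already in the Euclidean plane. We also extend the algorithm to instances with vertex weights.
\end{abstract}

\section{Introduction}

Let $(P,w)$ be a finite metric space. A \emph{cut} is an ordered partition $(A,B)$ of $P$, and its \emph{value} is $\sum_{x\in A}\sum_{y\in B}w(x,y)$. The metric \maxcut{} problem asks for a cut of maximum value. Such a cut also minimizes the sum of the distances inside the two parts, so the same problem is known as \emph{min-sum 2-clustering}. In \minbis{} we ask for a cut of minimum value subject to $|A|=|B|$.

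The case in which $P$ is a set of points in $\R^d$ has been studied since the 1990s, see the survey of Bern and Eppstein~\cite{BE}. Most of what is known concerns approximation. Fernandez de la Vega and Kenyon~\cite{FK} gave a polynomial-time approximation scheme for metric \maxcut{}, and their paper also contains a proof that the problem is NP-hard in general metrics. There are approximation schemes for min-sum 2-clustering~\cite{Indyk} and for metric \minbis{}~\cite{FKK}, and there are small coresets for \maxcut{} in fixed dimension~\cite{FS}.

Much less is known about exact solutions. Ageev, Kel'manov, and Pyatkin~\cite{AKP} proved that Euclidean \maxcut{} is NP-hard when $d$ is part of the input. Bilu, Daniely, Linial, and Saks~\cite{BDLS} solved metric instances under the promise that the optimum is stable. Karpinski, Lingas, and Sledneu~\cite{KLS} took up the long-standing question of the exact complexity of geometric cuts and bisections, and gave polynomial-time algorithms for the line and for tree metrics. This leaves the following.

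\begin{question}
Can \maxcut{} and \minbis{} be solved in polynomial time for points in the Euclidean plane, or in $\R^d$ for fixed $d\geq 2$?
\end{question}

We are not aware even of a quasi-polynomial algorithm or a fully polynomial approximation scheme for $d=2$. For several other clustering criteria, optimal clusters can be separated by lines or spheres, and one can try all such separations~\cite{CRW,IKI}. In our problem the natural separating surface is the zero set of a signed sum of $n$ distance functions, and its description is as long as that of the cut.

\paragraph{Cells with few states.}
Our algorithm has a parallel in the work of Kisfaludi-Bak, Okrasa, and Rz\k{a}\.zewski~\cite{KOR} on list homomorphisms in geometric intersection graphs, which builds on the clique-based separators of de Berg et al.~\cite{BBKMZ}. They group nearby objects into cells and show that the complexity is governed by how much information a cell can hold. If all but a few objects in a cell must get the same color, then one can afford to guess what happens in the cell. If the objects of a cell can make many independent choices, then stacking gadgets almost on top of each other can give strong lower bounds, an idea that we borrow in Section~\ref{sec:lower}. One of their algorithms is a win-win argument: either few cells cover the instance, or the geometry offers another way to simplify it.

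At first sight cuts belong to the hard side of this picture. Every point of a cell can take either side, and it is noted in~\cite{KOR} that with arbitrary edge weights a single clique is already hard. We show that for metric weights, optimality restricts the behavior of a cell enough to make guessing affordable.

\paragraph{Our contribution.}
Our main result holds in all metrics of bounded doubling dimension (see Section~\ref{sec:prelim} for the definition). Call a cut \emph{almost maximum} if its value is at least the optimum minus the smallest distance between two distinct points.

\begin{theorem}\label{thm:main}
Given an $n$-point metric of doubling dimension at most $D$, one can list all almost maximum cuts deterministically, using $n^{2^{\Oh(D^2)}}$ arithmetic operations and comparisons. In particular, for every fixed $D$, \maxcut{} is polynomial-time solvable in metrics of doubling dimension at most $D$ with rational distances.
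\end{theorem}

The slack in the definition lets us round irrational distances, which answers the question for \maxcut{}.

\begin{theorem}\label{thm:euclid}
Fix $d$, and let $P\subseteq\Q^d$ be a finite set with Euclidean distances.
\begin{enumerate}[(a)]
\item A Turing machine can compute in polynomial time a list of cuts that contains every maximum cut of $P$.
\item A maximum cut can be found in polynomial time on a real RAM with square roots. A Turing machine can find a cut within additive error $2^{-\beta}$ of the optimum in time polynomial in $\beta$ and the input length.
\end{enumerate}
\end{theorem}

Thus the only remaining obstacle on a Turing machine is to compare two sums of square roots, as it is for shortest paths with Euclidean edge lengths. For the $\ell_1$ and $\ell_\infty$ norms Theorem~\ref{thm:main} applies directly. The longest tour problem behaves differently: it is easy for fixed polyhedral norms and NP-hard in Euclidean $\R^3$~\cite{BFJTWW}.

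In Section~\ref{sec:structure} we study the \emph{margin} of a point, that is, the loss caused by moving it to the other side. An exchange argument shows that a tight group of points with small margins forces distant points of the opposite side to have large margins. In Section~\ref{sec:algo} we turn this into a branching algorithm. We keep a set of undecided points and know how many of them go to each side. In a cell of small diameter, points with large margins can be found by sorting. If there are few such points, then the median of the cell serves as a reference point from which we can classify distant points. In both cases, one of constantly many guesses correctly places a constant fraction of the undecided points of one side. So the search tree has constant degree and logarithmic depth.

Some of the ingredients have counterparts in approximation algorithms. Placing the points with a clear preference first is central in~\cite{KS}, and unbalanced clusterings are treated separately in~\cite{Indyk,KSS}. Isolating a dense group by taking a smallest ball with many points is standard, see~\cite{HM}. Unlike an approximation algorithm, we cannot afford to misplace a single point.

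In Section~\ref{sec:lower} we turn to \minbis{}. Here a tiny region can hold many independent choices, and stacking gives hardness.

\begin{theorem}\label{thm:bisection}
\minbis{} is NP-hard for points with rational coordinates in the Euclidean plane.
\end{theorem}

Section~\ref{sec:weighted} extends Theorem~\ref{thm:main} to vertex weights and repeated points, and Section~\ref{sec:conclusion} lists some open problems.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Metric spaces.}
Throughout, $(P,w)$ is a metric space with $n\geq2$ points, and $\mu>0$ is the smallest distance between distinct points. Balls are closed. For $X,Y\subseteq P$ we write $w(X,Y)=\sum_{x\in X}\sum_{y\in Y}w(x,y)$ and $w(x,Y)=w(\{x\},Y)$. Note that $w(X,X)$ counts each unordered pair twice.

Let $D$ be a positive integer. The space has \emph{doubling dimension} at most $D$ if, for every $\delta$, every subset of diameter at most $\delta$ can be partitioned into at most $2^D$ sets of diameter at most $\delta/2$. By a volume argument, finite subsets of a $d$-dimensional normed space have doubling dimension at most $4d$. We use the dimension only through the following fact.

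\begin{observation}\label{obs:cells}
Let $X\subseteq P$ have diameter at most $R$, and let $0<r\leq R$. In polynomial time one can partition $X$ into at most $(4R/r)^D$ sets of diameter at most $r$, called \emph{cells}.
\end{observation}
\begin{proof}
Greedily choose a maximal subset of $X$ with pairwise distances greater than $r/2$, and assign every point of $X$ to a chosen point within distance $r/2$. Halving the diameter $\lceil\log_2(2R/r)\rceil$ times splits $X$ into at most $(4R/r)^D$ sets, each containing at most one chosen point.
\end{proof}

\paragraph{Cuts and margins.}
The sets $A$ and $B$ are the \emph{sides} of a cut $(A,B)$. Given the cut, define
\[
f(x)=w(x,A)-w(x,B),\qquad
m(x)=\begin{cases}-f(x)&\text{if }x\in A,\\ f(x)&\text{if }x\in B.\end{cases}
\]
We call $m(x)$ the \emph{margin} of $x$, and put $m(X)=\sum_{x\in X}m(x)$. Moving $x$ to the other side decreases the value by exactly $m(x)$. This gives the following.

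\begin{observation}\label{obs:sign}
In an almost maximum cut every margin is at least $-\mu$. In particular, $f(x)>\mu$ implies $x\in B$, and $f(x)<-\mu$ implies $x\in A$.
\end{observation}

\section{Structure of almost maximum cuts}\label{sec:structure}

In this section $(A,B)$ is an almost maximum cut. We first compute the effect of moving many points at once.

\begin{lemma}\label{lem:exchange}
For all $X\subseteq A$ and $Y\subseteq B$ we have
\[
m(X)+m(Y)\geq 2w(X,Y)-w(X,X)-w(Y,Y)-\mu.
\]
\end{lemma}
\begin{proof}
Let $A'=A\setminus X$ and $B'=B\setminus Y$. The value of $(A'\cup Y,B'\cup X)$ minus the value of $(A,B)$ is
\[
w(X,A')-w(X,B')+w(Y,B')-w(Y,A').
\]
This equals $-m(X)-m(Y)+2w(X,Y)-w(X,X)-w(Y,Y)$, and it is at most $\mu$.
\end{proof}

The next lemma is our main source of large margins. Its proof exchanges two sets of different sizes.

\begin{lemma}\label{lem:steep}
Let $z\in P$, $R\geq\mu$, and $M\geq0$. Suppose that one side contains $p$ points that are within distance $R$ of $z$ and have margins at most $M$. Let $q$ be a real number with $1\leq q\leq p/8$. Then fewer than $q$ points $y$ of the other side satisfy both
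\[
w(y,z)\geq\frac{2M+6pR}{q}\qquad\text{and}\qquad m(y)\leq p\cdot w(y,z).
\]
\end{lemma}
\begin{proof}
Let $X$ consist of the $p$ given points. Suppose that the other side has a set $Y$ of $j=\lceil q\rceil$ points satisfying both conditions. Then $j\leq p/4$, and $T=w(z,Y)$ is at least $2M+6pR$. The triangle inequality gives
\[
w(X,Y)\geq pT-pjR,\qquad w(X,X)\leq2p^2R,\qquad w(Y,Y)\leq2jT.
\]
By Lemma~\ref{lem:exchange}, which is symmetric in the two sides,
\[
pM+pT\geq 2pT-2pjR-2p^2R-2jT-\mu\geq\tfrac32pT-\tfrac52p^2R-\mu.
\]
Hence $T\leq2M+5pR+2\mu/p<2M+6pR$, a contradiction.
\end{proof}

\section{Algorithm for metrics of bounded doubling dimension}\label{sec:algo}

\subsection{Recognizing points with large margins}\label{sec:recognize}

A \emph{state} consists of a partition $P=A_0\cup B_0\cup U$ and integers $a,b\geq0$ with $a+b=|U|$. The points of $U$ are \emph{undecided}. A cut $(A,B)$ \emph{agrees} with the state if $A_0\subseteq A$, $B_0\subseteq B$, and $|B\cap U|=b$.

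Until the end of Section~\ref{sec:progress} we fix a state and an almost maximum cut $(A,B)$ that agrees with it. The algorithm knows the state but not the cut. By exchanging the names of the sides, we assume that $b\leq a$. We write
\[
N=|U|,\qquad k=b,\qquad B_U=B\cap U,
\]
and assume that $k\geq1$. Each side contains at least $k$ points of $U$.

A \emph{proposal} is a set $X\subseteq U$ together with the name of a side. Its \emph{size} is $|X|$, and it is \emph{correct} if $X$ is contained in that side.

The function $g(x)=w(x,A_0\cup U)-w(x,B_0)$ can be computed from the state, and
\begin{equation}\label{eq:fg}
f(x)=g(x)-2w(x,B_U).
\end{equation}
By the triangle inequality, for all $x,y\in P$,
\begin{equation}\label{eq:order}
g(x)\geq g(y)\quad\Longrightarrow\quad f(x)\geq f(y)-2k\cdot w(x,y).
\end{equation}

\paragraph{Points in one cell.}
Sort a nonempty set $C\subseteq U$ by nondecreasing $g$, breaking ties by a fixed order. For an integer $1\leq t\leq|C|$, let $\Bot_t(C)$ consist of the first $t$ points and $\Top_t(C)$ of the last $t$ points. We always propose $\Bot_t(C)$ for $A$ and $\Top_t(C)$ for $B$. The \emph{median} of $C$ is the point in position $\lceil|C|/2\rceil$.

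When a number $\Delta$ has been specified, we call a point \emph{firm} if its margin is greater than $3k\Delta$, and \emph{soft} otherwise.

\begin{lemma}\label{lem:cell}
Let $C\subseteq U$ have diameter at most $\Delta$, where $\Delta\geq\mu$.
\begin{enumerate}[(a)]
\item If $C\cap B$ has at least $t$ firm points, then $\Top_t(C)$ is correct. If $C\cap A$ has at least $t$ firm points, then $\Bot_t(C)$ is correct.
\item If more than half of the points of $C$ are soft, then the median $z$ of $C$ satisfies $|f(z)|\leq5k\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), let $x\in\Top_t(C)$. Fewer than $t$ points come after $x$, so some firm $y\in C\cap B$ has $g(y)\leq g(x)$. By \eqref{eq:order} we get $f(x)>3k\Delta-2k\Delta\geq\mu$, and so $x\in B$ by Observation~\ref{obs:sign}. The second statement is symmetric.

For (b), every soft point $y$ has $-\mu\leq m(y)\leq3k\Delta$, and thus $|f(y)|\leq3k\Delta$. There are soft points $y,y'\in C$ with $g(y)\leq g(z)\leq g(y')$. Applying \eqref{eq:order} to both pairs proves the claim.
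\end{proof}

\paragraph{Points far from a cell.}
Once a reference point $z\in U$ has been chosen, we write
\[
\|x\|=w(x,z)\qquad\text{and}\qquad F(x)=g(x)-g(z)-2k\|x\|.
\]
The function $F$ is what $f-f(z)$ would be if all of $B_U$ were located at $z$. By \eqref{eq:fg},
\[
f(x)-f(z)-F(x)=2\sum_{y\in B_U}\bigl(\|x\|+\|y\|-w(x,y)\bigr),
\]
so the triangle inequality gives
\begin{equation}\label{eq:F}
0\leq f(x)-f(z)-F(x)\leq4\sum_{y\in B_U}\min(\|x\|,\|y\|).
\end{equation}
For $R>0$ we define two more proposals, for $A$ and $B$ respectively:
\begin{align*}
\Far_A(z,R)&=\{x\in U:\ \|x\|\geq128R\ \text{ and }\ F(x)<-k\|x\|/4\},\\
\Far_B(z,R)&=\{x\in U:\ \|x\|\geq128R\ \text{ and }\ F(x)>k\|x\|/4\}.
\end{align*}

\begin{lemma}\label{lem:far}
Let $R\geq\mu$. Suppose that $|f(z)|\leq5kR$, and that at most $k/32$ points $y\in B_U$ have $\|y\|>R$. Then $\Far_A(z,R)$ and $\Far_B(z,R)$ are both correct. Their union contains every $x\in U$ with $\|x\|\geq128R$ and $m(x)>k\|x\|/2$.
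\end{lemma}
\begin{proof}
If $\|x\|\geq128R$, then \eqref{eq:F} gives
\[
|f(x)-F(x)|\leq5kR+4kR+k\|x\|/8<k\|x\|/5.
\]
So if $|F(x)|>k\|x\|/4$, then $f(x)$ has the sign of $F(x)$ and $|f(x)|>k\|x\|/20>\mu$. Correctness follows from Observation~\ref{obs:sign}. Conversely, $m(x)>k\|x\|/2$ implies $|F(x)|>k\|x\|/2-k\|x\|/5>k\|x\|/4$.
\end{proof}

\subsection{Finding a large correct proposal}\label{sec:progress}

Let $\Lambda=2^{64D^2}$; we have not optimized the constants. All proposals below are computed from the state alone. We first show how to place $\Omega(k)$ points. This is enough when $k$ is comparable to $N$.

\begin{lemma}\label{lem:balanced}
If $k\geq\Lambda$, then in polynomial time one can compute at most $\Lambda$ proposals, one of which is correct and has size at least $k/\Lambda$.
\end{lemma}
\begin{proof}
Let $t=\lfloor k/128\rfloor$, so that $k/256\leq t\leq k/128$. Let $\rho(j)$ be the smallest radius of a ball that is centered in $U$ and contains all but at most $j$ points of $U$. Since $N-4t\geq2$, we have $\rho(t)\geq\rho(4t)\geq\mu$. We compare these two radii.

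\medskip\noindent\emph{Case 1: $\rho(t)<2^{15}\rho(4t)$.}
In this case a bounded number of cells suffices. Put $R=\rho(t)$, and let $W$ be the set of points of $U$ in a ball attaining $\rho(t)$. Define
\[
r=2^{-19}R,\qquad J_1=2^{22D},\qquad \Delta=\frac{r}{2^{10}J_1},\qquad J_2=(2^{32}J_1)^D,
\]
and note that $512J_2\leq\Lambda$. The diameter of $W$ is at most $2R$. By Observation~\ref{obs:cells}, we can partition $W$ into at most $J_1$ \emph{coarse} cells of diameter at most $r$, and also into at most $J_2$ \emph{fine} cells of diameter at most $\Delta$. As $|W|\geq k>J_2$, some fine cell has two points, so $\mu\leq\Delta$.

Let $\tau=\lceil t/(2J_2)\rceil\geq k/\Lambda$. We propose $\Bot_\tau(C)$ and $\Top_\tau(C)$ for every fine cell $C$ with at least $\tau$ points. Suppose, for contradiction, that none of these proposals is correct. By Lemma~\ref{lem:cell}(a), the number of firm points in $W$ is at most $2J_2(\tau-1)<t$.

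Let $p=\lceil t/J_1\rceil$. Call a coarse cell \emph{$A$-heavy} if it contains at least $p$ soft points of $A$, and define \emph{$B$-heavy} cells in the same way. At most $J_1(p-1)<t$ soft points of $A\cap W$ lie outside the $A$-heavy cells, and likewise for $B$. Each side has at least $k>3t$ points in $U$, so heavy cells of both kinds exist. Moreover, all but at most $4t$ points of $U$ lie in heavy cells.

Consider an $A$-heavy cell and a $B$-heavy cell, possibly the same one. Let $\delta$ be the smallest distance between a point of the first and a point of the second. Apply Lemma~\ref{lem:exchange} to $p$ soft points of $A$ in the first cell and $p$ soft points of $B$ in the second. We obtain
\[
6pk\Delta\geq2p^2\delta-2p^2r-\mu.
\]
Since $3k\Delta/p\leq768J_1\Delta\leq r$ and $\mu\leq r$, this gives $\delta\leq3r$. Thus every point of an $A$-heavy cell is within distance $5r$ of every point of a $B$-heavy cell. It follows that the union of all heavy cells has diameter at most $10r$. Hence $\rho(4t)\leq10r<2^{-15}\rho(t)$, contrary to the assumption of this case.

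\medskip\noindent\emph{Case 2: $\rho(t)\geq2^{15}\rho(4t)$.}
In this case one cell contains almost all of $U$. Let $C$ be the set of points of $U$ in a ball attaining $\rho(4t)$. Let $\Delta=2\rho(4t)$, and let $z$ be the median of $C$. We propose
\[
\Bot_t(C),\qquad\Top_t(C),\qquad\Far_A(z,\Delta),\qquad\Far_B(z,\Delta).
\]
We may assume that the first two proposals are incorrect. By Lemma~\ref{lem:cell}(a), each side then has fewer than $t$ firm points in $C$. As $|C|>4t$, Lemma~\ref{lem:cell}(b) gives $|f(z)|\leq5k\Delta$. At most $4t\leq k/32$ points of $U$ are at distance more than $\Delta$ from $z$. So Lemma~\ref{lem:far} applies with $R=\Delta$, and the last two proposals are correct.

It remains to bound their size. Each side has at least $k-5t\geq k/2$ soft points in $C$. Apply Lemma~\ref{lem:steep} to each side, with $p=\lceil k/2\rceil$, $R=\Delta$, $M=3k\Delta$, and $q=t/4$. The distance threshold in that lemma is at most
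\[
12k\Delta\cdot\frac{1024}{k}<2^{14}\Delta\leq\rho(t).
\]
By the minimality of $\rho(t)$, more than $t$ points $x\in U$ have $\|x\|\geq\rho(t)$. On each side, fewer than $t/4$ of them have $m(x)\leq k\|x\|/2$. By Lemma~\ref{lem:far}, all the others belong to one of the last two proposals. So one of these proposals has size at least $t/4\geq k/\Lambda$.
\end{proof}

If $k$ is much smaller than $N$, then placing $\Omega(k)$ points in $A$ achieves little. The next lemma covers this situation.

\begin{lemma}\label{lem:unbalanced}
If $k\geq\Lambda$ and $N\geq\Lambda k$, then in polynomial time one can compute three proposals, one of which is correct and either places at least $k/64$ points in $B$, or places at least $N/\Lambda$ points in $A$.
\end{lemma}
\begin{proof}
Let $t=\lfloor N/2^{26D}\rfloor$, so that $t\geq10k$ and $t/4\geq N/\Lambda$. Let $\rho$ be the smallest radius of a ball that is centered in $U$ and contains at least $t$ points of $U$. Let $C$ consist of $t$ points of $U$ in such a ball, and let $z$ be the median of $C$. Put $\Delta=2\rho\geq\mu$ and $R=2^{12}\Delta$. The proposals are
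\[
\Bot_{\lceil t/4\rceil}(C)\ \text{ for }A,\qquad
S=\{x\in U:F(x)>6k\Delta\}\ \text{ for }B,\qquad
\Far_A(z,R)\ \text{ for }A.
\]

\smallskip\noindent\emph{The first proposal.}
If it is correct, we are done. Otherwise, by Lemma~\ref{lem:cell}(a), the set $C\cap A$ has fewer than $t/4$ firm points. Since $|C\cap B|\leq k\leq t/10$, the set $C\cap A$ has more than $t/2\geq5k$ soft points. Lemma~\ref{lem:cell}(b) gives $|f(z)|\leq5k\Delta$.

\smallskip\noindent\emph{The second proposal.}
By \eqref{eq:F}, every $x\in S$ has $f(x)\geq F(x)+f(z)>k\Delta\geq\mu$. Thus $S$ is correct, and we are done if $|S|\geq k/64$. Assume that $|S|<k/64$. Using \eqref{eq:F} again, we get
\begin{equation}\label{eq:flat}
m(y)=f(y)\leq11k\Delta+4k\|y\|\qquad\text{for all }y\in B_U\setminus S.
\end{equation}
Apply Lemma~\ref{lem:steep} to $p=5k$ soft points of $C\cap A$, with radius $\Delta$, $M=3k\Delta$, and $q=k/64$. The distance threshold is $2304\Delta<R$. By \eqref{eq:flat}, every $y\in B_U\setminus S$ with $\|y\|>R$ has $m(y)\leq5k\|y\|$, so there are fewer than $k/64$ such points. Consequently, all but at most $k/32$ points $y\in B_U$ lie outside $S$ and have $\|y\|\leq R$. By \eqref{eq:flat}, their margins are at most $5kR$.

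\smallskip\noindent\emph{The third proposal.}
The assumptions of Lemma~\ref{lem:far} now hold, so $\Far_A(z,R)$ is correct. Apply Lemma~\ref{lem:steep} to $p=\lceil k/2\rceil$ of the points of $B_U$ just found, with radius $R$, $M=5kR$, and $q=k/16$. The distance threshold is at most $256R$. So all but fewer than $k/16$ of the points $x\in A\cap U$ with $\|x\|\geq256R$ have $m(x)>k\|x\|/2$. By Lemma~\ref{lem:far}, these points belong to $\Far_A(z,R)$.

Finally, the points $x\in U$ with $\|x\|<256R=2^{21}\rho$ form a set of diameter at most $2^{22}\rho$. By Observation~\ref{obs:cells}, this set splits into at most $2^{25D}$ cells of diameter at most $\rho/2$. By the minimality of $\rho$, each cell has fewer than $t$ points. So the set has at most $2^{25D}t\leq N/2$ points, and
\[
|\Far_A(z,R)|\geq N/2-k-k/16\geq N/\Lambda.\qedhere
\]
\end{proof}

\subsection{Putting the pieces together}

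\begin{proof}[Proof of Theorem~\ref{thm:main}]
We run a recursive procedure from each of the $n+1$ states with $U=P$. In a given state, let $k=\min(a,b)$ and $N=a+b$.

If $k<\Lambda$, we output the at most $n^\Lambda$ cuts that agree with the state. Otherwise we compute the proposals of Lemma~\ref{lem:balanced} if $N<\Lambda k$, and those of Lemma~\ref{lem:unbalanced} if $N\geq\Lambda k$. These computations are well defined whether or not an almost maximum cut agrees with the state. To \emph{apply} a proposal, we move its points from $U$ to $A_0$ or $B_0$, and decrease $a$ or $b$ accordingly. We recurse on every resulting state in which $a,b\geq0$ and the product $ab$ is at most $1-\Lambda^{-2}$ times its previous value.

Suppose that an almost maximum cut agrees with a state in which $k\geq\Lambda$. If $N<\Lambda k$, then Lemma~\ref{lem:balanced} gives a correct proposal of size at least $k/\Lambda\geq N/\Lambda^2$. Otherwise Lemma~\ref{lem:unbalanced} gives a correct proposal that contains at least a $1/\Lambda$ fraction of the undecided points of one side. In both cases the procedure recurses on the resulting state, and the cut agrees with it. By induction, every almost maximum cut is output. At the end we compute the values of all output cuts and keep those within $\mu$ of the best.

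Initially $ab\leq n^2$, so the depth of the recursion is at most $2\Lambda^2\ln n+1$. Each call makes at most $\Lambda$ recursive calls. The total number of operations is therefore
\[
\Lambda^{2\Lambda^2\ln n+1}\cdot n^{\Lambda+\Oh(1)}=n^{2^{\Oh(D^2)}}.
\]
Every test involving distances determines the sign of a linear combination of them, with rational coefficients of $\Oh(D^2+\log n)$ bits. So for fixed $D$ and rational distances, the bit complexity is polynomial as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Let $w$ be the Euclidean metric on $P$. Choose a positive rational $\xi\leq\mu/n^2$ with polynomially many bits. For each pair of distinct points, compute a rational number $w'(x,y)=w'(y,x)$ with
\[
w(x,y)+\xi\leq w'(x,y)\leq w(x,y)+2\xi.
\]
Then $w'$ is a metric and $w\leq w'\leq2w$. Halving a $w$-diameter twice halves the $w'$-diameter, so $w'$ has doubling dimension at most $8d$.

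Passing from $w$ to $w'$ increases the value of each cut by an amount between $0$ and $\xi n^2/2\leq\mu$. The smallest distance in $w'$ is at least $\mu$. Hence every maximum cut for $w$ is almost maximum for $w'$, and Theorem~\ref{thm:main} gives (a). For (b), evaluate every listed cut, exactly or with error at most $2^{-\beta-1}$, and return the best one.
\end{proof}

\section{Lower bound for minimum bisection}\label{sec:lower}

In a minimum bisection, two very close points tend to take different sides, and it matters little which point takes which side. Such a pair stores one bit. We stack these pairs near the cusp of the curve $y^2=x^3$, at positions where any two of them interact with almost the same coefficient. In this section $\|\cdot\|$ is the Euclidean norm, and the constants in $\Oh(\cdot)$ are absolute.

\begin{proof}[Proof of Theorem~\ref{thm:bisection}]
We reduce from \textsc{Partition}~\cite{Karp}: given positive integers $a_1,\dots,a_\ell$, decide whether $\sum_i\sigma_ia_i=0$ for some signs $\sigma_i\in\{-1,1\}$. Let $S=\sum_ia_i$ and $K=cS$, where $c$ is a sufficiently large integer constant. Put
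\[
\varepsilon=K^{-4\ell-6},\qquad t_i=K^{-i},\qquad o_i=(t_i^2,t_i^3).
\]
The $i$-th \emph{gadget} consists of the two points $o_i\pm(\varepsilon a_i,0)$. The resulting $2\ell$ points have rational coordinates of polynomial length.

Describe a bisection by signs $s(x)\in\{-1,1\}$. Its value is a constant plus $E/2$, where
\[
E=-\sum_{\{x,y\}}s(x)s(y)\|x-y\|
\]
and the sum is over unordered pairs of distinct points.

\medskip\noindent\emph{Every gadget is split.}
Let $Q_i\in\{-2,0,2\}$ be the sum of the signs in gadget $i$, so $\sum_iQ_i=0$. Moving each point to the center of its gadget shows that
\[
E=-\sum_{i<j}Q_iQ_j\|o_i-o_j\|+\Oh(\ell^2\varepsilon S).
\]
If all $Q_i$ are zero, then $E=\Oh(K^{-4\ell-3})$. Otherwise let $i$ be the first index with $Q_i\neq0$. Then $\sum_{j>i}Q_j=-Q_i$, and $\|o_j\|\leq\|o_i\|/K^2$ for $j>i$. Replacing all these $o_j$ by the origin gives
\[
E=\bigl(4+\Oh(\ell^2/K^2)\bigr)\|o_i\|+\Oh(K^{-4\ell-3})\geq K^{-2\ell}.
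\]
So a minimum bisection separates the two points of every gadget.

\medskip\noindent\emph{The interaction of two gadgets.}
Consider any bisection that splits all gadgets, and let $\sigma_i$ be the sign of the right point of gadget $i$. The pair inside this gadget contributes $2\varepsilon a_i$ to $E$. For $i<j$, let $\psi(u)=\|o_i-o_j+(u,0)\|$. For $|u|\leq\varepsilon S$ we have $\psi(u)\geq K^{-2\ell}$, and thus $|\psi'''(u)|\leq3/\psi(u)^2\leq3K^{4\ell}$. By Taylor's formula, the four pairs between gadgets $i$ and $j$ contribute
\[
-\sigma_i\sigma_j\sum_{\alpha,\alpha'\in\{-1,1\}}\alpha\alpha'\,\psi(\alpha\varepsilon a_i-\alpha'\varepsilon a_j)
=4\varepsilon^2\psi''(0)\,\sigma_i\sigma_ja_ia_j+\Oh(\varepsilon^3S^3K^{4\ell}).
\]
Write $\theta=t_j/t_i\leq1/K$. Since $o_i-o_j=\bigl(t_i^2(1-\theta^2),\,t_i^3(1-\theta^3)\bigr)$, we have
\[
\psi''(0)=\frac{(1-\theta^3)^2}{\bigl((1-\theta^2)^2+t_i^2(1-\theta^3)^2\bigr)^{3/2}}=1+\Oh(K^{-2}).
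\]
Summing over all pairs gives
\[
E=2\varepsilon S-2\varepsilon^2\sum_ia_i^2+2\varepsilon^2\Bigl(\sum_i\sigma_ia_i\Bigr)^2+\varepsilon^2\cdot\Oh\bigl(S^2K^{-2}+S^5K^{-6}\bigr).
\]
For large $c$, the last term has absolute value at most $\varepsilon^2/2$. Let $E_0=2\varepsilon S-2\varepsilon^2\sum_ia_i^2$. The minimum of $E$ is at most $E_0+\varepsilon^2/2$ for a yes-instance, and at least $E_0+3\varepsilon^2/2$ for a no-instance. Computing the distances to polynomially many bits therefore gives a rational threshold on the value that separates the two cases.
\end{proof}

Because of this gap, the hardness does not come from comparing sums of square roots. It also excludes the analogue of the additive approximation in Theorem~\ref{thm:euclid}(b), unless $\mathrm{P}=\mathrm{NP}$.

\section{Weighted generalizations}\label{sec:weighted}

\paragraph{Vertex weights.}
Let $h\colon P\to\Q$, and suppose that we maximize $w(A,B)+\sum_{x\in B}h(x)$. Weights of large absolute value can prescribe the sides of some points, so this includes the list version of the problem.

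\begin{theorem}
Theorem~\ref{thm:main} also holds with arbitrary vertex weights.
\end{theorem}
\begin{proof}
Add $h(x)$ to both $f(x)$ and $g(x)$. The margin is still the loss caused by moving one point. So Observation~\ref{obs:sign}, Lemma~\ref{lem:exchange}, and equation \eqref{eq:fg} remain true, and the algorithm's analysis uses nothing else about the objective. When the names of the sides are exchanged, replace $h$ by $-h$; this shifts all values by the same constant.
\end{proof}

\paragraph{Repeated points.}
Suppose that the input is a list $x_1,\dots,x_n$ in which points may repeat. For $\eta>0$, the function $w(x_i,x_j)+\eta|i-j|$ is a metric on the indices. Halving each of the two summands twice shows that it has doubling dimension at most $2D+2$. If $\eta$ is small enough, its maximum cuts are maximum cuts of the original instance. Our algorithm only tests signs of linear combinations of distances, so it can treat $\eta$ as an infinitesimal. Thus one maximum cut can still be found with $n^{2^{\Oh(D^2)}}$ operations.

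\section{Conclusion and open problems}\label{sec:conclusion}

We end with three directions that our results leave open.

\paragraph{Dependence on the dimension.}
The exponent of our algorithm is enormous even in the plane. For general metrics it cannot be made polynomial in $D$ unless NP has quasi-polynomial algorithms, since every $n$-point metric has doubling dimension at most $\lceil\log_2n\rceil$. Can it be reduced to $2^{\Oh(D)}$? Can Euclidean \maxcut{} be solved in time $n^{d^{\Oh(1)}}$?

\paragraph{More parts.}
Is min-sum clustering polynomial-time solvable in the plane for three parts, or for every fixed number of parts? Lemma~\ref{lem:steep} applies to any two parts of an optimal clustering. However, the undecided points of the other parts add an error to \eqref{eq:fg} that we do not control.

\paragraph{Bisections.}
The reduction in Section~\ref{sec:lower} uses coordinates with polynomially many bits, so it does not prove strong NP-hardness. We also do not know the complexity of finding a \emph{maximum} bisection in the plane. Our algorithm does not apply to it, because the exchange in Lemma~\ref{lem:steep} changes the sizes of the sides.

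\begin{thebibliography}{99}\small

\bibitem{AKP} A.~A. Ageev, A.~V. Kel'manov, and A.~V. Pyatkin. NP-hardness of the Euclidean Max-Cut problem. \emph{Doklady Mathematics} 89, 2014.

\bibitem{BFJTWW} A.~Barvinok, S.~P. Fekete, D.~S. Johnson, A.~Tamir, G.~J. Woeginger, and R.~Woodroofe. The geometric maximum traveling salesman problem. \emph{J. ACM} 50, 2003.

\bibitem{BBKMZ} M.~de Berg, H.~L. Bodlaender, S.~Kisfaludi-Bak, D.~Marx, and T.~C. van der Zanden. A framework for Exponential-Time-Hypothesis-tight algorithms and lower bounds in geometric intersection graphs. \emph{SIAM J. Comput.} 49, 2020.

\bibitem{BE} M.~Bern and D.~Eppstein. Approximation algorithms for geometric problems. In D.~S. Hochbaum, editor, \emph{Approximation Algorithms for NP-Hard Problems}. PWS, 1997.

\bibitem{BDLS} Y.~Bilu, A.~Daniely, N.~Linial, and M.~Saks. On the practically interesting instances of MAXCUT. In \emph{STACS}, 2013.

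\bibitem{CRW} V.~Capoyleas, G.~Rote, and G.~Woeginger. Geometric clusterings. \emph{J. Algorithms} 12, 1991.

\bibitem{FKK} W.~Fernandez de la Vega, M.~Karpinski, and C.~Kenyon. Approximation schemes for metric bisection and partitioning. In \emph{SODA}, 2004.

\bibitem{FK} W.~Fernandez de la Vega and C.~Kenyon. A randomized approximation scheme for metric MAX-CUT. \emph{J. Comput. Syst. Sci.} 63, 2001.

\bibitem{FS} G.~Frahling and C.~Sohler. Coresets in dynamic geometric data streams. In \emph{STOC}, 2005.

\bibitem{HM} S.~Har-Peled and M.~Mendel. Fast construction of nets in low-dimensional metrics and their applications. \emph{SIAM J. Comput.} 35, 2006.

\bibitem{IKI} M.~Inaba, N.~Katoh, and H.~Imai. Applications of weighted Voronoi diagrams and randomization to variance-based $k$-clustering. In \emph{SoCG}, 1994.

\bibitem{Indyk} P.~Indyk. A sublinear time approximation scheme for clustering in metric spaces. In \emph{FOCS}, 1999.

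\bibitem{Karp} R.~M. Karp. Reducibility among combinatorial problems. In \emph{Complexity of Computer Computations}. Plenum, 1972.

\bibitem{KLS} M.~Karpinski, A.~Lingas, and D.~Sledneu. Optimal cuts and partitions in tree metrics in polynomial time. \emph{Inf. Process. Lett.} 113, 2013.

\bibitem{KS} M.~Karpinski and W.~Schudy. Linear time approximation schemes for the Gale--Berlekamp game and related minimization problems. In \emph{STOC}, 2009.

\bibitem{KOR} S.~Kisfaludi-Bak, K.~Okrasa, and P.~Rz\k{a}\.zewski. Computing list homomorphisms in geometric intersection graphs. arXiv:2202.08896, 2022.

\bibitem{KSS} A.~Kumar, Y.~Sabharwal, and S.~Sen. Linear-time approximation schemes for clustering problems in any dimensions. \emph{J. ACM} 57, 2010.

\end{thebibliography}

\end{document}
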